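\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Generator comparison, state space collapse,\\ and cutoff for Kawasaki dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Kawasaki dynamics for a finite-range lattice gas in a cube of side $n$ in $\Z^d$. Under the Dobrushin--Shlosman mixing condition, we prove total variation cutoff at time $\frac{d}{2\kappa}n^2\log n$, where $\kappa$ is the first nonzero eigenvalue of the linearized hydrodynamic equation. The dimension, the boundary condition and the density in $(0,1)$ are arbitrary, and the dynamics need not be monotone or of gradient type. The result covers the ferromagnetic Ising model at every temperature above the critical one. The proof shares two themes with the approach to Stein's method that Braverman and Dai developed for many-server queues: generator coupling and state space collapse.
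\end{abstract}

\section{Introduction}

This paper is about Kawasaki dynamics, the standard model of a lattice gas or binary alloy that relaxes to equilibrium while conserving its number of particles. There are $N$ particles in the cube $\{1,\dots,n\}^d$, at most one per site. They interact through a finite-range potential. They jump to empty neighboring sites at rates for which the canonical Gibbs measure $\mu$ is reversible. The main example is the Ising model at fixed magnetization.

Let $\Delta_n(t)$ be the total variation distance from $\mu$ at time $t$, maximized over initial configurations. Suppose that $N/n^d\to\rho\in(0,1)$ and that the Gibbs measures are strongly mixing. Theorem~\ref{thm:main} shows that for every $\eps\in(0,1)$,
\begin{equation}\label{eq:intro}
\Delta_n\big((1-\eps)t_n\big)\to1\quad\text{and}\quad\Delta_n\big((1+\eps)t_n\big)\to0,
\qquad\text{where } t_n=\frac{d}{2\kappa}\,n^2\log n .
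\end{equation}
This abrupt transition is called \emph{cutoff}. Here $\kappa$ is the first nonzero Neumann eigenvalue of $-\nabla\cdot D\nabla$ on the unit cube, and $D$ is the Green--Kubo diffusion matrix at density $\rho$.

For Glauber dynamics, which has no conservation law, Lubetzky and Sly \cite{LS13,LS16} proved cutoff for the Ising model throughout the high-temperature phase. For Kawasaki dynamics, the spectral gap of Lu and Yau \cite{LY} and the logarithmic Sobolev inequality of \cite{Yau,CMR} bound the mixing time by $Cn^2\log n$, with an unspecified constant. Sharper results for conservative lattice gases have centered on the simple exclusion process. Wilson \cite{Wil} gave a lower bound by lifting an eigenfunction of the Laplacian, and Lacoin \cite{Lac1,Lac2} proved cutoff on the segment and the circle. Higher dimensions are addressed in the preprint \cite{Chen}, and systems with reservoirs in \cite{GJMM,Sal}. These works use the fact that the mean density of simple exclusion solves a closed linear equation, which fails when the particles interact. To our knowledge, cutoff for the Kawasaki dynamics of the lattice Ising model was open at every finite temperature, even for $d=1$.

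The difficulty lies in the range of scales. Normalize the slowest modes of the density so that they are of order one in equilibrium. They may start at order $n^{d/2}$, and \eqref{eq:intro} requires their exact decay rate all the way down. The hydrodynamic limit of Varadhan and Yau \cite{VY} describes them with an error $o(n^{d/2})$. Finer results, such as \cite{FGW,JM,LaSe}, concern Bernoulli reference measures and times of order $n^2$. We need an error that is small relative to the \emph{current} size of the modes, for a time of order $n^2\log n$.

We obtain it by an argument that loosely parallels a framework of Braverman and Dai \cite{BD}, which builds on work of Barbour \cite{Bar} and Gurvich \cite{Gur}. That framework compares a high-dimensional Markov chain with a low-dimensional diffusion in three steps. In our case the diffusion is an Ornstein--Uhlenbeck (OU) process, and it approximates a vector $Y$ of finitely many slow modes.

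\textbf{Component 1.} We solve the Poisson equation of the OU process. Only linear right-hand sides are needed, and the solutions are multiples of the coordinates.

\textbf{Component 2.} We lift these solutions to functions of the configuration and compare the two generators on them. The main error is a divergence in configuration space. In steady state its mean vanishes, as in the basic adjoint relationship used in \cite{BD}. Out of equilibrium, we show that it is small compared with $a$ whenever the law of the chain has a density with $L^2(\mu)$ norm $e^{O(a^2)}$.

\textbf{Component 3.} We prove a form of state space collapse (SSC). As long as $|Y|$ stays of order $a$, the $L^2(\mu)$ norm of the density is rapidly driven down to $e^{O(a^2)}$. Thus the slow modes control the whole distance from equilibrium.

Components 2 and 3 each supply the hypothesis of the other. We apply them alternately, reducing $a$ by a constant factor each time. This parallels the recursion between SSC and moment bounds in \cite{BD}. Since all errors are relative, no rate of homogenization is required, and the argument is the same in every dimension.

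Two substantial theorems are used as inputs: the logarithmic Sobolev inequality of \cite{Yau,CMR} and the fluctuation--dissipation relation of \cite{VY}. Several other techniques are also borrowed. Splitting entropy into a coarse and a fine part is the two-scale method of \cite{GOVW}, and factorization over overlapping boxes goes back to \cite{Cesi}. The Feynman--Kac estimate is standard in hydrodynamics \cite{KL}, and deviations of the size considered here were studied for simple exclusion in \cite{GQ}. The Fourier comparison of ensembles follows \cite{DT}. The use of hypercontractivity to bound mixing times follows \cite{Gross,DSC}.

\subsection{Notation}
Configurations are elements $\eta$ of $\{0,1\}^{\Z^d}$, and $N_Q=\sum_{x\in Q}\eta_x$. For a nearest-neighbor bond $b$, the configuration $\eta^b$ has the two values on $b$ exchanged, and $\nabla_bf(\eta)=f(\eta^b)-f(\eta)$. The shift by $x$ is $T_x$, and $e_1,\dots,e_d$ are the unit vectors. A function is local if it depends on finitely many sites. Lattice distances use the maximum norm, and $Q_\ell=[-\ell,\ell]^d\cap\Z^d$. For a measure $m$ we write $m[f]$ for the integral and $\Ent_m(f)=m[f\log f]-m[f]\log m[f]$. The constants $C,c>0$ may change from line to line, but never depend on $n$ or the boundary condition.

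\subsection{Outline for Rest of Paper}
Section~\ref{sec:models} defines the lattice gas and its diffusion model, and states the two inputs. Section~\ref{sec:main} gives the results. Section~\ref{sec:flux} contains equilibrium estimates and a representation of local functions as divergences. Section~\ref{sec:gen} carries out Components 1 and 2, and Section~\ref{sec:ssc} carries out Component 3. Section~\ref{sec:proof} proves the theorem. Four of the lemmas are proved in Appendix~\ref{app}.

\section{Models}\label{sec:models}

\subsection{The Lattice Gas}
Fix a translation-invariant potential $(U_A)$, where $U_A$ is a real function of $\eta_A$ that vanishes when the diameter of $A$ exceeds $r$. Given a finite set $Q$, a boundary condition $\tau$ and a chemical potential $\lambda\in\R$, the Gibbs measure is
\[
\nu_{Q,\lambda}^\tau(\eta)\ \propto\ \exp\Big(-\sum_{A\cap Q\ne\emptyset}U_A(\eta)+\lambda N_Q(\eta)\Big),\qquad \eta=\tau\text{ off }Q .
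\]
Let $\tau^y$ be $\tau$ flipped at $y$. We assume the Dobrushin--Shlosman condition \cite{DS}, uniformly in $\lambda$. That is, there are $C,c>0$ such that
\begin{equation}\label{eq:SM}
\left|\frac{\nu_{Q,\lambda}^{\tau^y}(\eta_A=\sigma)}{\nu_{Q,\lambda}^{\tau}(\eta_A=\sigma)}-1\right|\le Ce^{-c\dist(y,A)}
\end{equation}
for all finite $Q$, all $A\subset Q$ and $y\notin Q$, and all $\sigma,\tau,\lambda$. This holds for every potential at high enough temperature, and for every potential when $d=1$.

Under \eqref{eq:SM} there is a unique infinite-volume Gibbs measure $\nu_\lambda$, and it is translation invariant. Changing boundary sites one at a time gives, for $w$ depending on the sites of $A\subset Q$,
\begin{equation}\label{eq:bulk}
\big|\nu_{Q,\lambda}^\tau[w]-\nu_\lambda[w]\big|\le C\|w\|_\infty\sum_{y\notin Q}e^{-c\dist(y,A)} .
\end{equation}
Local expectations under $\nu_\lambda$ are continuous in $\lambda$, and $\lambda\mapsto\nu_\lambda[\eta_0]$ is an increasing bijection onto $(0,1)$. We denote its inverse by $\lambda(\cdot)$.

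The canonical measure $\mu_{Q,k}^\tau=\nu_{Q,\lambda}^\tau(\,\cdot\mid N_Q=k)$ does not depend on $\lambda$. We write
\[
\Pi_Qf(\eta)=\mu^{\eta}_{Q,N_Q(\eta)}[f]
\]
for the conditional expectation of $f$ given $N_Q$ and the configuration outside $Q$.

The jump rates $c_b$ are strictly positive, translation-covariant local functions that satisfy detailed balance: $c_b(\eta)=c_b(\eta^b)\exp(-\sum_A\nabla_bU_A(\eta))$. The Metropolis and heat-bath rates are examples. Put
\[
L_Qf=\sum_{b\subset Q}c_b\nabla_bf,\qquad L=L_{\Z^d},\qquad j_i=c_{\{0,e_i\}}(\eta_0-\eta_{e_i}).
\]
The function $j_i$ is the current across the bond $\{0,e_i\}$. Our first input is the following.

\begin{proposition}[\cite{Yau,CMR}]\label{prop:lsi}
There is a constant $C$ such that, for every cube $Q$ of side $s$, every canonical measure $m=\mu_{Q,k}^\tau$ and every function $g$,
\[
\Ent_m(g^2)\le Cs^2\,m[g(-L_Qg)] .
\]
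In particular, the spectral gap of $L_Q$ is at least $c/s^2$.
\end{proposition}

Now let $V=\{1,\dots,n\}^d$. Take any boundary conditions $\tau=\tau_n$ and any integers $N=N_n$ with $N/n^d\to\rho\in(0,1)$. Kawasaki dynamics is the chain with generator $L_V$ on the support of $\mu=\mu_{V,N}^\tau$. We also put $\nu=\nu_{V,\lambda_n}^\tau$, where $\lambda_n$ is chosen so that $\nu[N_V]=N$. By \eqref{eq:bulk}, $\nu_{\lambda_n}[\eta_0]=N/n^d+O(1/n)$, so $\lambda_n\to\lambda(\rho)$.

\subsection{Slow Modes and Diffusion Model}
Let $\chi=\sum_x\Cov_{\nu_{\lambda(\rho)}}(\eta_0,\eta_x)$. The diffusion matrix $D$ is the symmetric matrix given by
\[
z\cdot Dz=\frac1{2\chi}\ \inf_{g\text{ local}}\ \sum_{i=1}^d\nu_{\lambda(\rho)}\Big[c_{\{0,e_i\}}\Big(z_i(\eta_0-\eta_{e_i})+\sum_x\nabla_{\{0,e_i\}}T_xg\Big)^2\Big].
\]
It is positive definite \cite{SY,VY}. For a local function $w$, let $S_\ell w=\sum_{|y|\le\ell-\sqrt\ell}T_yw$. Our second input is the fluctuation--dissipation relation, which we need only at the single density $\rho$.

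\begin{proposition}[\cite{VY}]\label{prop:fd}
For each $i$ and each $\gamma>0$ there is a local function $g_i$ with the following property. If
\[
w_i=j_i+\sum_{l=1}^dD_{il}(\eta_{e_l}-\eta_0)-Lg_i\quad\text{and}\quad W_{i,\ell}=S_\ell w_i-\Pi_{Q_\ell}S_\ell w_i,
\]
then
\[
\limsup_{\ell\to\infty}\ |Q_\ell|^{-1}\,\nu_{\lambda(\rho)}\big[W_{i,\ell}(-L_{Q_\ell})^{-1}W_{i,\ell}\big]\le\gamma .
\]
\end{proposition}

Let $0=\kappa_0<\kappa_1\le\kappa_2\le\cdots$ be the eigenvalues of the form $\int\nabla\psi\cdot D\nabla\psi$ on $H^1((0,1)^d)$. Let $\psi_0=1,\psi_1,\dots$ be an orthonormal basis of $L^2$ consisting of the corresponding eigenfunctions, and put $\kappa=\kappa_1$.

Associate to $x\in V$ the cell $\prod_i((x_i-1)/n,x_i/n)$. For $\phi\in L^2$, let $\phi_x$ be the average of $\phi$ over this cell, and define
\[
X(\phi)=n^{-d/2}\sum_{x\in V}\phi_x\big(\eta_x-\nu[\eta_x]\big).
\]
Note that $X(\psi_0)=0$ on the support of $\mu$. The slow modes are $Y_k=X(\psi_k)$. We write $Y=(Y_1,\dots,Y_K)$ and $\Gamma=\operatorname{diag}(\kappa_1,\dots,\kappa_K)$, where $K$ will be fixed independently of $n$, and $|Y|$ is the Euclidean norm. The diffusion model for $Y$, on the time scale $n^2$, is the OU process with generator
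\begin{equation}\label{eq:OU}
Gf(y)=\sum_{k=1}^K\kappa_k\big(-y_k\,\partial_kf(y)+\chi\,\partial_{kk}f(y)\big).
\end{equation}

\section{Main Results}\label{sec:main}

Let $\Delta_n(t)=\max_\eta\|e^{tL_V}(\eta,\cdot)-\mu\|_{\mathrm{TV}}$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:SM}. Let $d\ge1$, let the boundary conditions be arbitrary, and let $N/n^d\to\rho\in(0,1)$. Put $t_n=\frac d{2\kappa}n^2\log n$. Then for every $\eps\in(0,1)$,
\[
\lim_{n\to\infty}\Delta_n\big((1-\eps)t_n\big)=1\qquad\text{and}\qquad\lim_{n\to\infty}\Delta_n\big((1+\eps)t_n\big)=0 .
\]
Moreover, the relative entropy with respect to $\mu$ at time $(1+\eps)t_n$ tends to zero, uniformly in the initial configuration.
\end{theorem}

The proof is in Section~\ref{sec:proof}. For the Ising model, the theorem applies up to the critical point.

\begin{corollary}
Consider the nearest-neighbor ferromagnetic Ising model on $\Z^d$ at inverse temperature $\beta<\beta_c(d)$, with rates that are invariant under the lattice symmetries. Then $D$ is a scalar. For any boundary conditions and any limiting magnetization in $(-1,1)$, Kawasaki dynamics in $V$ has cutoff at time $\frac{d}{2\pi^2D}\,n^2\log n$.
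\end{corollary}

\begin{proof}
Symmetry makes $D$ a scalar, so $\kappa=\pi^2D$. It remains to check \eqref{eq:SM}. Ding, Song and Sun \cite{DSS} proved that, in an arbitrary external field, the influence of one spin on another is at most its value in zero field. For $\beta<\beta_c$ that value decays exponentially with the distance \cite{ABF}.

The ratio in \eqref{eq:SM} equals $\nu_{Q,\lambda}^\tau[h\mid\eta_A=\sigma]/\nu_{Q,\lambda}^\tau[h]$. Here $h$ depends only on the neighbors of $y$ and lies between two positive constants. Changing $\sigma$ one site at a time and using the monotone coupling, we see that the numerator varies by at most $C\sum_{x\in A}e^{-c|x-y|}$. This gives \eqref{eq:SM}.
\end{proof}

\begin{remark}
Theorem~\ref{thm:main} gives the mixing time to first order. We do not determine the width of the cutoff window or the profile inside it. With the present method, that would require at least a rate in Proposition~\ref{prop:fd}.
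\end{remark}

\section{Flux Representation}\label{sec:flux}

We begin with three routine consequences of \eqref{eq:SM}, proved in Section~\ref{app:static}.

\begin{lemma}\label{lem:static}
(a) Let $F=\sum_{x\in V}F_x$, where $F_x$ depends only on the sites within distance $\ell$ of $x$. Then for all $\theta\in\R$,
\[
\nu\big[e^{\theta(F-\nu[F])}\big]\le\exp\Big(C_\ell\,\theta^2\sum_x\|F_x\|_\infty^2\Big).
\]
(b) If $Q$ is a cube and $\nu_{Q,\lambda}^\tau[N_Q]=k$ is an integer, then $\nu_{Q,\lambda}^\tau(N_Q=k)\ge c|Q|^{-1/2}$, uniformly in $\lambda$.

\noindent(c) Uniformly for $\lambda$ in a compact set, for every cube $Q$ and every integer $0\le k\le|Q|$,
\[
-\log\nu_{Q,\lambda}^\tau(N_Q=k)\le C\,\frac{(k-\nu_{Q,\lambda}^\tau[N_Q])^2}{|Q|}+C\log(2|Q|).
\]
\end{lemma}

Call a sequence of functions $R=R_n$ \emph{$\gamma$-small} if $\nu[e^{R^2/\gamma}]$ stays bounded as $n\to\infty$. A sum of two $\gamma$-small functions is $4\gamma$-small, and uniformly bounded functions are $\gamma$-small for every $\gamma$. By part (a), $X(\phi)$ is $C\|\phi\|_{L^2}^2$-small. By part (b), $\mu\le Cn^{d/2}\nu$. Hence a $\gamma$-small function satisfies
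\begin{equation}\label{eq:tail}
\mu(|R|\ge u)\le Cn^{d/2}e^{-u^2/\gamma}.
\end{equation}

Call a local function $w$ \emph{neutral} if $\nu_\lambda[w]=0$ for every $\lambda$. The functions $w_i$ of Proposition~\ref{prop:fd} are neutral, by reversibility and translation invariance. For a product measure, a neutral function has zero canonical mean. For a Gibbs measure this holds up to an exponentially small error, as we prove in Section~\ref{app:canon}.

\begin{lemma}\label{lem:canon}
Let $w$ be neutral. If a cube $Q$ contains the support of $w$ at distance at least $t$ from $Q^c$, then $\|\Pi_Qw\|_\infty\le C_w|Q|^{1/2}e^{-ct}$.
\end{lemma}

A \emph{flux} is a finite family $J=(J_b)$ of functions with $J_b(\eta^b)=-J_b(\eta)$. We put
\[
\Div J=\sum_bc_bJ_b,\qquad |J|^2=\sum_bc_bJ_b^2 .
\]
For example, $L_Qg$ is the divergence of $(\nabla_bg)_{b\subset Q}$.

\begin{lemma}\label{lem:flux}
Let $w$ be neutral and fix $\ell$. For large $n$, each of the functions $w$ and $\Pi_{Q_\ell}S_\ell w$ can be written as $\Div J+O(e^{-cn^{1/4}})$, where $J$ involves only bonds and sites within distance $3\sqrt n$ of the origin. The sum $\sum_b\|J_b\|_\infty$ is at most $C_w$ in the first case and at most $C_we^{-c\sqrt\ell}$ in the second.
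\end{lemma}

\begin{proof}
Suppose that $\Pi_{Q_s}h=0$. A canonical measure on $Q_s$ gives mass at least $e^{-Cs^d}$ to each point of its support. The spectral gap therefore gives
\[
\|e^{tL_{Q_s}}h\|_\infty\le\min\big(1,e^{Cs^d-ct/s^2}\big)\|h\|_\infty .
\]
Integrating in $t$, we find $g$ with $L_{Q_s}g=h$ and $\|g\|_\infty\le Cs^{d+2}\|h\|_\infty$. So $h=\Div J$ with $\sum_b\|J_b\|_\infty\le Cs^{2d+2}\|h\|_\infty$.

Let $\xi_s=\Pi_{Q_s}S_\ell w$ for $s=\ell,2\ell,4\ell,\dots$. Each summand of $S_\ell w$ is supported at distance at least $\sqrt s-C_w$ from $Q_s^c$. Lemma~\ref{lem:canon} thus gives $\|\xi_s\|_\infty\le C_we^{-c\sqrt s}$. By the tower property, $\Pi_{Q_{2s}}(\xi_s-\xi_{2s})=0$. Apply the first paragraph to these differences and add, stopping at the first $s\ge\sqrt n$. This proves the claim for $\xi_\ell$. For $w$, take $\ell=1$, so that $S_\ell w=w$, and include the additional difference $w-\Pi_{Q_1}w$.
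\end{proof}

\section{The Generator Coupling}\label{sec:gen}

From now on, time is speeded up by $n^2$. Thus $\eta(t)$ has generator $n^2L_V$ and semigroup $P_t$, and $Y(t)=Y(\eta(t))$. Norms $\|\cdot\|_p$ of functions of $\eta$ refer to $\mu$. We write $\cE(f,g)=\mu[f(-L_Vg)]$ and $\cE(g)=\cE(g,g)=\frac12\sum_{b\subset V}\mu[c_b(\nabla_bg)^2]$. A \emph{subdensity} is a function $f\ge0$ with $\mu[f]\le1$, and $\Prob_f$ is the path measure with initial measure $f\mu$. The stationary path measure is $\Prob_\mu$.

\subsection{Poisson Equation}
The function $h(y)=y_k$ has mean zero under the stationary law of \eqref{eq:OU}. Its Poisson equation $Gf_h=h$ is solved by $f_h(y)=-y_k/\kappa_k$. Dropping the constant factor, we look for a function $F$ of the configuration such that
\[
F\approx Y_k\qquad\text{and}\qquad n^2L_VF\approx-\kappa_kY_k .
\]
The direct lifting $F=Y_k$ does not work, because $n^2L_VY_k$ contains the currents multiplied by a diverging factor $n$. We correct it with the functions $g_i$ of Proposition~\ref{prop:fd}.

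\subsection{Generator Coupling}
The next lemma describes the difference between the two generators on the corrected function. It is proved in Section~\ref{app:gen}.

\begin{lemma}\label{lem:gen}
Fix $k\ge1$ and $\gamma>0$. For large $n$ there are a function $F$, a flux $J$ on the bonds of $V$, and $\gamma$-small functions $R,R'$ such that
\begin{equation}\label{eq:gen}
F=Y_k+R,\qquad n^2L_VF=-\kappa_kY_k+R'+n^2\Div J .
\end{equation}
Moreover, with constants depending on $k$ and $\gamma$,
\begin{equation}\label{eq:genbounds}
|\nabla_bF|+|J_b|\le Cn^{-1-d/2},\qquad\nu\big(n^2|J|^2>\gamma\big)\le e^{-cn^d}.
\end{equation}
\end{lemma}

The term $n^2\Div J$ is not small pointwise. However, reversibility and the Cauchy--Schwarz inequality give, for every flux on the bonds of $V$ and every $g$,
\begin{equation}\label{eq:bar}
\mu[g^2\Div J]=-\frac12\sum_b\mu\big[c_bJ_b\nabla_b(g^2)\big]\le\Big(2\,\cE(g)\,\mu\big[g^2|J|^2\big]\Big)^{1/2}\le\cE(g)+\frac12\mu\big[g^2|J|^2\big].
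\end{equation}
For $g=1$ the equality reads $\mu[\Div J]=0$, which contains the basic adjoint relationship $\mu[L_VF]=0$. For general $g$, \eqref{eq:bar} bounds the defect in that relationship under the measure $g^2\mu$.

\subsection{One Step of the Dynamics}

\begin{lemma}\label{lem:step}
Fix $K$, $\eps\in(0,1)$ and $M>0$. There is $\delta\in(0,1)$ such that, for large $n$, all $a\in[\log n,\delta n^{d/2}]$ and all subdensities $f$,
\[
\Prob_f\Big(\sup_{t\le1}\big|Y(t)-e^{-t\Gamma}Y(0)\big|>\eps a\Big)\le e^{-\delta a^2}+\|f\|_2\,e^{-Ma^2}.
\]
\end{lemma}

\begin{proof}
Fix $k\le K$ and apply Lemma~\ref{lem:gen}, with $\gamma$ to be chosen. Dynkin's formula gives $Y_k(t)=Y_k(0)-\kappa_k\int_0^tY_k(s)\,ds+Z_t$, where
\[
Z_t=\mathcal M_t+R(\eta(0))-R(\eta(t))+\int_0^tR'(\eta(s))\,ds+I_t,\qquad I_t=\int_0^tn^2\Div J(\eta(s))\,ds,
\]
and $\mathcal M$ is a martingale with $\mathcal M_0=0$. Solving this linear equation shows that
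\[
\sup_{t\le1}|Y_k(t)-e^{-\kappa_kt}Y_k(0)|\le2\sup_{t\le1}|Z_t| .
\]
It therefore suffices to keep each of the five terms of $Z_t$ below $u=\eps a/(10\sqrt K)$.

The chain jumps at total rate at most $Cn^{d+2}$, and the jumps of $F$ are at most $Cn^{-1-d/2}$. Hence $\exp(\theta\mathcal M_t-C\theta^2t)$ is a supermartingale for $|\theta|\le n^{1+d/2}$. From any initial state, $\sup_{t\le1}|\mathcal M_t|>u$ thus has probability at most $2e^{-c_\gamma u^2}$.

We estimate the other terms under $\Prob_\mu$. The stationary chain visits a set $E$ during $[0,1]$ with probability at most $Cn^{d+2}\mu(E)$. Combine this with \eqref{eq:tail} and \eqref{eq:genbounds}. Outside an event of probability $n^C(e^{-u^2/\gamma}+e^{-c_\gamma n^d})$, we have $|R|\le u$, $|R'|\le u$ and $n^2|J|^2\le\gamma$ throughout $[0,1]$.

By \eqref{eq:bar}, the self-adjoint operator $L_V+\theta\Div J-\frac12\theta^2|J|^2$ is nonpositive for every real $\theta$. The Feynman--Kac formula gives
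\[
\E_\mu\exp\Big(\theta I_t-\frac{\theta^2}2\int_0^tn^2|J|^2(\eta(s))\,ds\Big)\le1 .
\]
So for fixed $t\le1$, the event that $|I_t|>u/2$ while $n^2|J|^2\le\gamma$ on $[0,1]$ has probability at most $2e^{-u^2/(8\gamma)}$. The integrand of $I_t$ is bounded by a power of $n$. A union bound over a time grid with polynomially many points therefore controls $\sup_{t\le1}|I_t|$.

Let $\mathcal B$ be the event that one of the four non-martingale terms exceeds $u$ in absolute value, for some $t\le1$ and $k\le K$. We have shown that
\[
\Prob_\mu(\mathcal B)\le n^C\big(e^{-u^2/(8\gamma)}+e^{-c_\gamma n^d}\big).
\]
Choose first $\gamma$ and then $\delta$ so small that this is at most $e^{-2Ma^2}$ for $\log n\le a\le\delta n^{d/2}$ and large $n$. Then $\Prob_f(\mathcal B)\le\|f\|_2\,\Prob_\mu(\mathcal B)^{1/2}\le\|f\|_2e^{-Ma^2}$. Decreasing $\delta$ accounts for the $K$ martingales.
\end{proof}

\section{State Space Collapse}\label{sec:ssc}

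Lemma~\ref{lem:step} is useful only when $\log\|f\|_2=O(a^2)$. This is a condition on the law of all $n^d$ occupation variables, whereas the lemma tracks only $K$ modes. The next two lemmas close the gap. The first says that the constant in the logarithmic Sobolev inequality can be made as small as we like, at a cost that depends only on the slow modes.

\begin{lemma}\label{lem:ssc}
For every $\zeta>0$ there are $K_0$ and $C_*$ such that, for $K\ge K_0$, large $n$ and all $g$ with $\mu[g^2]=1$,
\[
\Ent_\mu(g^2)\le\zeta n^2\cE(g)+C_*\big(\mu[g^2|Y|^2]+\log n\big).
\]
\end{lemma}

Let $P_t^a$ be the semigroup of the chain killed outside $\{|Y|\le a\}$. It is self-adjoint in $L^2(\mu)$. Hence $P_t^af$ is the density at time $t$ of the surviving part of $\Prob_f$.

\begin{lemma}\label{lem:hyper}
For every $\vartheta>0$ there are $K_0$ and $C_*$ such that, for $K\ge K_0$, large $n$, all $a\ge\log n$ and all subdensities $f$,
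\begin{equation}\label{eq:killed}
\|P_1^af\|_2\le e^{C_*a^2}\max(1,\|f\|_2)^{\vartheta}.
\end{equation}
In addition, every probability density $f$ satisfies
\begin{equation}\label{eq:hyper}
\log\|P_tf\|_2\le2e^{-ct}\log\|f\|_2\qquad\text{for all }t\ge0 .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:ssc}]
Let $m=g^2\mu$. For $A\subset V$, define the conditional relative entropy
\[
H_A=m\Big[\log\frac{m(\eta_A\mid\eta_{V\setminus A})}{\nu(\eta_A\mid\eta_{V\setminus A})}\Big]\ge0 .
\]
Since $\mu\ge\nu$ on the support of $\mu$, we have $\Ent_\mu(g^2)\le H_V$. It therefore suffices to bound $H_V$.

We first reduce to smaller cubes. Let $A,B\subset V$, and let $\nu'$ be $\nu$ conditioned on the configuration outside $A\cup B$. Strong subadditivity of Shannon entropy gives
\[
H_{A\cup B}+H_{A\cap B}\le H_A+H_B+m\Big[\log\frac{\nu'(\eta_{A\setminus B},\eta_{B\setminus A})}{\nu'(\eta_{A\setminus B})\,\nu'(\eta_{B\setminus A})}\Big].
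\]
By \eqref{eq:SM}, the last term is at most $Cn^d\exp(-c\dist(A\setminus B,B\setminus A))$.

Let $s=\lfloor\omega n\rfloor$, with $\omega>0$ to be chosen. Cover $\{1,\dots,n\}$ by subintervals of length $s$, so that consecutive ones overlap in at least $s/3$ points and no point lies in more than four. Let $\mathcal Q$ be the family of products of these intervals. Its size is bounded in terms of $\omega$. Apply the inequality above repeatedly, adding one interval at a time in one coordinate at a time. For large $n$ we obtain
\begin{equation}\label{eq:cover}
H_V\le\sum_{B\in\mathcal Q}H_B+1 .
\end{equation}

Next, split $H_B$ by conditioning on $N_B$. Given $N_B$ and the configuration outside $B$, both $\mu$ and $\nu$ reduce to the canonical measure on $B$, so Proposition~\ref{prop:lsi} bounds the conditional part. The remaining part is at most $m[-\log\nu(N_B\mid\eta_{V\setminus B})]$, and Lemma~\ref{lem:static}(c) applies to it. Thus
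\begin{equation}\label{eq:HB}
H_B\le Cs^2\sum_{b\subset B}\mu\big[c_b(\nabla_bg)^2\big]+Cs^{-d}\,m\Big[\big(N_B-\nu[N_B\mid\eta_{V\setminus B}]\big)^2\Big]+C\log n .
\end{equation}
Each bond lies in at most $4^d$ of the cubes. Fix $\omega$ so that the first terms add up to at most $\frac12\zeta n^2\cE(g)$.

Let $1_B$ be the indicator of the union of the cells of $B$, and let $\phi_B$ be its projection onto the closed span of $\{\psi_k:k>K_0\}$. On the support of $\mu$,
\[
n^{-d/2}\big(N_B-\nu[N_B\mid\eta_{V\setminus B}]\big)=\sum_{k=1}^{K_0}\langle1_B,\psi_k\rangle Y_k+X(\phi_B)-R_B,
\]
where $R_B=n^{-d/2}(\nu[N_B\mid\eta_{V\setminus B}]-\nu[N_B])$. The sum over $k$ is at most $|Y|$ in absolute value.

Let $\gamma>0$. Indicators of subcubes of the unit cube form a relatively compact subset of $L^2$. Hence $\|\phi_B\|_{L^2}$ is uniformly small when $K_0$ is large, and we may choose $K_0$ so that every $X(\phi_B)$ is $\gamma$-small.

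The function $R_B$ is also $\gamma$-small. By \eqref{eq:bulk}, the sites farther than $\sqrt n$ from $B^c$ contribute $o(1)$ to it. There are $O(n^{d-1/2})$ other sites in $B$. By Jensen's inequality and Lemma~\ref{lem:static}(a), their contribution is sub-Gaussian with variance parameter $O(n^{-1/2})$.

For a $\gamma$-small function $R$, the entropy inequality gives $m[R^2]\le\gamma H_V+O(1)$. Inserting these bounds in \eqref{eq:cover} and \eqref{eq:HB}, we find
\[
H_V\le\tfrac12\zeta n^2\cE(g)+C_\omega\big(m[|Y|^2]+\gamma H_V+\log n\big)
\]
for large $n$. Take $\gamma=1/(2C_\omega)$ and rearrange.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hyper}]
Choose $\zeta$ with $2e^{-4/\zeta}\le\vartheta$. By Lemma~\ref{lem:ssc}, every $g$ supported in $\{|Y|\le a\}$ satisfies
\[
\Ent_\mu(g^2)\le\zeta n^2\cE(g)+2C_*a^2\mu[g^2].
\]
We now follow Gross's argument. Let $h=P_t^af$, which we may assume is not identically zero, and let $p=p(t)=1+e^{4(t-1)/\zeta}$. Then $p'=4(p-1)/\zeta$. The standard inequality $\cE(h^{p-1},h)\ge4(p-1)p^{-2}\cE(h^{p/2})$ yields
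\[
\frac d{dt}\log\|h\|_{p}=\frac{p'p^{-2}\Ent_\mu(h^p)-n^2\cE(h^{p-1},h)}{\mu[h^p]}\le2C_*a^2\,\frac{p'}{p^2}.
\]
Since $p(1)=2$, integration gives $\|P_1^af\|_2\le e^{C_*a^2}\|f\|_{p(0)}$. Interpolation between $L^1$ and $L^2$ gives $\|f\|_{p(0)}\le\max(1,\|f\|_2)^{2(p(0)-1)}$. This proves \eqref{eq:killed}.

The same computation on $[0,t]$, without killing and with Proposition~\ref{prop:lsi} in place of Lemma~\ref{lem:ssc}, proves \eqref{eq:hyper}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $\kappa'$ be the smallest eigenvalue larger than $\kappa$. When $\kappa_K\ge\kappa'$, write $Y=(Y',Y'')$, where $Y'$ collects the modes with eigenvalue $\kappa$. The lower bound needs an initial law under which $Y'$ is large and dominates $Y''$. The next lemma, proved in Section~\ref{app:init}, provides one.

\begin{lemma}\label{lem:init}
Let $\bar a=n^{d/2}/\log n$. There is a constant $C_0$, independent of $K$, such that for each fixed $K$ as above and large $n$,
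\[
\mu\big(|Y''|\le|Y'|,\ \bar a/2\le|Y'|\le2\bar a\big)\ge e^{-C_0\bar a^2}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We fix the constants in the following order. Put $\Theta=2e^\kappa$ and $\vartheta=1/(2\Theta^2)$. Take $K_0$ and $C_*$ from Lemma~\ref{lem:hyper}, and fix $K\ge K_0$ with $\kappa_K\ge\kappa'$. Put $\alpha=\max(8\Theta^2C_*,4C_0)$. Then \eqref{eq:killed} gives, for every subdensity $f$ and every $a\ge\log n$,
\begin{equation}\label{eq:renew}
\|f\|_2\le e^{\alpha a^2}\quad\Longrightarrow\quad\|P_1^{2a}f\|_2\le e^{(4C_*+\vartheta\alpha)a^2}\le e^{\alpha(a/\Theta)^2}.
\end{equation}
Next take any $\eps_0$ with
\[
0<\eps_0<\min\big(1-e^{-\kappa},\ \tfrac12(e^{-\kappa}-e^{-\kappa'})\big).
\]
Finally, take $\delta$ from Lemma~\ref{lem:step}, with tolerance $\eps_0/2$ and $M=\alpha+1$. Write $\mathcal D=\sup_{t\le1}|Y(t)-e^{-t\Gamma}Y(0)|$. For $\log n\le a\le\delta n^{d/2}$ we then have
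\begin{equation}\label{eq:loss}
\|f\|_2\le e^{\alpha a^2}\quad\Longrightarrow\quad\Prob_f(\mathcal D>\eps_0a/2)\le2e^{-\delta\log^2n}.
\end{equation}

\medskip\noindent\emph{Upper bound.} Let $q=e^{-\kappa}+\eps_0$, so that $1/\Theta\le q<1$, and put $a_j=\delta n^{d/2}q^j$. The density of a point mass has $L^2$ norm at most $e^{Cn^d}$. By \eqref{eq:hyper}, its evolution $\hat f$ at time $T$ satisfies $\log\|\hat f\|_2\le Ce^{-cT}n^d$. By \eqref{eq:tail}, $\mu(|Y|>a_0)\le e^{-c'n^d}$ for some $c'>0$. Fix $T$, independent of $n$ and of the initial state, so large that
\[
\|\hat f\|_2\le e^{\alpha a_0^2}\qquad\text{and}\qquad\mu\big[\hat f1_{\{|Y|>a_0\}}\big]\le\|\hat f\|_2\,e^{-c'n^d/2}\le e^{-c'n^d/4}.
\]

Let $f_0=\hat f1_{\{|Y|\le a_0\}}$. As long as $a_j\ge\log n$, let $f_{j+1}$ be the density of the measure $\Prob_{f_j}(\eta(1)\in\cdot\,,\ \mathcal D\le\eps_0a_j)$. We claim that
\[
f_j\text{ is supported in }\{|Y|\le a_j\}\qquad\text{and}\qquad\|f_j\|_2\le e^{\alpha a_j^2}.
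\]
This holds for $j=0$. If it holds for $j$, then every retained path has $|Y(1)|\le qa_j=a_{j+1}$ and $\sup_{t\le1}|Y(t)|\le2a_j$. Hence $f_{j+1}\le P_1^{2a_j}f_j$. Since $a_j/\Theta\le a_{j+1}$, \eqref{eq:renew} gives the claim for $j+1$.

Let $j_*$ be the first index with $a_{j_*}<\log n$. Then $j_*\le\frac{d\log n}{2\log(1/q)}+1$. By \eqref{eq:loss}, the total mass $p_n$ discarded up to this index is at most $e^{-c\log^2n}$. The law of the chain at time $T+j_*$ is therefore a mixture. One component has weight $1-p_n$ and a probability density $\tilde f$ with $\log\|\tilde f\|_2\le2\alpha\log^2n$. The other has weight $p_n$.

Run the chain for a further time $t=C\log\log n$. If $C$ is large, \eqref{eq:hyper} gives $\Ent_\mu(P_t\tilde f)\le2\log\|P_t\tilde f\|_2\to0$. Every probability measure on the state space has relative entropy at most $Cn^d$, and $p_nn^d\to0$. By convexity, the relative entropy at time
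\[
\frac{d\log n}{2\log(1/q)}+O(\log\log n)
\]
tends to zero, uniformly in the initial state. As $\eps_0\to0$ we have $\log(1/q)\to\kappa$. Relative entropy is nonincreasing in time, so the entropy statement of the theorem follows. Pinsker's inequality gives $\Delta_n((1+\eps)t_n)\to0$.

\medskip\noindent\emph{Lower bound.} Let $\mathcal C=\{|Y''|\le|Y'|\}$ and $q_-=e^{-\kappa}-\eps_0\ge1/\Theta$. Call a path on $[0,1]$ \emph{regular} if $\mathcal D\le\eps_0|Y'(0)|$. By the choice of $\eps_0$, a regular path that starts in $\mathcal C$ satisfies
\begin{equation}\label{eq:regular}
q_-|Y'(0)|\le|Y'(1)|\le|Y'(0)|,\qquad\sup_{t\le1}|Y(t)|\le2|Y'(0)| .
\end{equation}
It also ends in $\mathcal C$, because $|Y''(1)|\le(e^{-\kappa'}+\eps_0)|Y'(0)|\le q_-|Y'(0)|$.

Let $j^*=\lceil(1-\eps)\frac d{2\kappa}\log n\rceil$. Take $\eps_0$ so small that $q_-^{j^*}\bar a/2\ge\log n$ for large $n$. Let $f_0$ now be the density of $\mu$ conditioned on the event in Lemma~\ref{lem:init}. Let $f_{j+1}$ be the density of $\Prob_{f_j}(\eta(1)\in\cdot\,,\ \text{the path is regular})$. By \eqref{eq:regular}, for $j\le j^*$ the function $f_j$ is supported in $\mathcal C\cap\{\log n\le|Y'|\le2\bar a\}$.

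The amplitude $|Y'|$ may now spread over many scales, so we control them all at once. We claim that
\begin{equation}\label{eq:levels}
\big\|f_j1_{\{|Y'|\le a\}}\big\|_2\le e^{\alpha a^2}\qquad\text{for all }a\ge\log n .
\end{equation}
For $j=0$, the left side vanishes if $a<\bar a/2$. Otherwise it is at most $e^{C_0\bar a^2}\le e^{\alpha a^2}$. For the induction step, \eqref{eq:regular} shows that
\[
f_{j+1}1_{\{|Y'|\le a\}}\le P_1^{2\Theta a}\big(f_j1_{\{|Y'|\le\Theta a\}}\big).
\]
Applying \eqref{eq:renew} with $\Theta a$ in place of $a$ completes the induction.

To bound the mass lost in one step, cover the support of $f_j$ by $O(\log n)$ shells $\{a/2<|Y'|\le a\}$ with $\log n\le a\le4\bar a$. For large $n$ we have $4\bar a\le\delta n^{d/2}$. A path that starts in such a shell and is not regular has $\mathcal D>\eps_0a/2$. By \eqref{eq:levels} and \eqref{eq:loss}, each shell loses mass at most $2e^{-\delta\log^2n}$. Summing over shells and steps gives $\mu[f_{j^*}]\to1$.

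Hence $\Prob_{f_0}(|Y(j^*)|\ge\log n)\to1$. On the other hand, $\mu(|Y|\ge\log n)\to0$ by \eqref{eq:tail}. The worst-case distance is at least the distance from the initial law $f_0\mu$, and it is nonincreasing in time. Therefore $\Delta_n((1-\eps)t_n)\ge\Delta_n(n^2j^*)\to1$.
\end{proof}

\appendix
\section{Proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:static} (Equilibrium Estimates)}\label{app:static}

(a) Reveal the sites of $V$ one at a time. By \eqref{eq:SM}, revealing $y$ changes the conditional mean of $F$ by at most $C_\ell\sum_x\|F_x\|_\infty e^{-c|x-y|}$. By Young's inequality, the squares of these bounds add up to at most $C_\ell\sum_x\|F_x\|_\infty^2$. The Azuma--Hoeffding inequality gives the claim.

(b) Put $v=|Q|e^{-|\lambda|}$. Given all other sites, the odds that a site is occupied lie between $ce^\lambda$ and $Ce^\lambda$. By \eqref{eq:SM},
\[
|\Cov(\eta_x,\eta_y)|\le C\Var(\eta_y)e^{-c|x-y|}\le Ce^{-|\lambda|}e^{-c|x-y|}.
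\]
Choose $S\subset Q$ with $|S|\ge c|Q|$ and all mutual distances larger than $r$. Given the configuration off $S$, the variables $(\eta_x)_{x\in S}$ are independent, with variances of order $e^{-|\lambda|}$. These two observations give
\begin{equation}\label{eq:var}
cv\le\Var(N_Q)\le Cv .
\end{equation}
With probability at least $1/2$, the conditional mean of $N_Q$ given the sites off $S$ is within $C\sqrt v$ of $k$. For a sum of independent Bernoulli variables with variance $\sigma^2$, the point probabilities differ from the Gaussian density by at most $C/\sigma^2$; see \cite{Pit}. So $N_Q=k$ has probability at least $c/\sqrt v$ once $v$ exceeds a constant $v_0$.

Suppose that $v\le v_0$. By exchanging particles and holes we may assume that $\lambda\le0$. Then $1\le k\le Cv$, and
\[
\nu_{Q,\lambda}^\tau(N_Q=k)\ge(1+Ce^\lambda)^{-|Q|}\binom{|Q|}k(ce^\lambda)^k\ge e^{-Cv}(cv/k)^k\ge c .
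\]

(c) Let $z=k-\nu_{Q,\lambda}^\tau[N_Q]$. If $|z|\ge c|Q|$, use the fact that every configuration has mass at least $e^{-C|Q|}$. Otherwise \eqref{eq:var} provides $\lambda'$ with $\nu_{Q,\lambda'}^\tau[N_Q]=k$ and $|\lambda'-\lambda|\le C|z|/|Q|$. By Jensen's inequality,
\[
\frac{\nu_{Q,\lambda}^\tau(N_Q=k)}{\nu_{Q,\lambda'}^\tau(N_Q=k)}=\nu_{Q,\lambda}^\tau\big[e^{(\lambda'-\lambda)(N_Q-k)}\big]\ge e^{-Cz^2/|Q|}.
\]
Now apply (b). \qed

\subsection{Proof of Lemma~\ref{lem:canon} (Canonical Means)}\label{app:canon}

We may assume that $t$ is large. By \eqref{eq:bulk} and neutrality,
\begin{equation}\label{eq:real}
|\nu_{Q,\lambda}^\tau[w]|\le C_we^{-c_1t}\qquad\text{for all }\lambda\in\R,
\end{equation}
for some $c_1>0$. Letting $\lambda\to\mp\infty$ settles the cases of $k=0$ and $k=|Q|$ particles. For any other $k$, choose $\lambda$ so that $\nu_{Q,\lambda}^\tau[N_Q]=k$. Put $v=|Q|e^{-|\lambda|}$ and consider the entire function
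\[
\Psi(z)=\nu_{Q,\lambda}^\tau\big[w\,e^{z(N_Q-k)}\big].
\]

For real $|x|\le2\pi$, \eqref{eq:var} gives $\nu_{Q,\lambda}^\tau[e^{x(N_Q-k)}]\le e^{Cvx^2}$. Let $\varrho=\min(2\pi,\theta\sqrt{t/v})$, with $\theta>0$ to be chosen. On the disc $|z|\le\varrho$ we have $|\Psi|\le C_we^{C\theta^2t}$. On its real diameter, \eqref{eq:real} at chemical potential $\lambda+z$ improves this to $|\Psi|\le C_we^{C\theta^2t-c_1t}$.

Seen from $iy$ with $|y|\le\varrho/2$, the diameter has harmonic measure at least $1/3$ in the half-disc. Since $\log|\Psi|$ is subharmonic, a small enough $\theta$ gives
\[
|\Psi(iy)|\le C_we^{C\theta^2t-c_1t/3}\le C_we^{-c_1t/4}\qquad\text{for }|y|\le\varrho/2 .
\]

If $\varrho<2\pi$, we must also treat $\varrho/2<|y|\le\pi$. Take the set $S$ from Section~\ref{app:static}, remove the support of $w$ from it, and condition on all other sites. Conditional independence gives
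\[
|\Psi(iy)|\le C_we^{-cvy^2}\le C_we^{-c\theta^2t/4}.
\]
Fourier inversion now shows that $|\nu_{Q,\lambda}^\tau[w1_{\{N_Q=k\}}]|\le C_we^{-ct}$. Divide by the probability that $N_Q=k$ and use Lemma~\ref{lem:static}(b). \qed

\subsection{Proof of Lemma~\ref{lem:gen} (Generator Difference)}\label{app:gen}

We may assume that $\gamma\le1$. It suffices to prove the lemma with $C\gamma$ in place of $\gamma$, where $C$ may depend on $k$ but not on $\gamma$.

\emph{Smooth approximation.} By the weak form of the Neumann problem, the extension of $D\nabla\psi_k$ by zero has distributional divergence $-\kappa_k\psi_k1_{(0,1)^d}$. Contract this field slightly toward the center of the cube and mollify it. We obtain $v\in C_c^\infty((0,1)^d;\R^d)$, and we may also choose $\phi\in C^\infty([0,1]^d)$, such that
\[
\|\phi-\psi_k\|_{H^1}^2+\|v-D\nabla\psi_k\|_{L^2}^2+\|\nabla\cdot v+\kappa_k\psi_k\|_{L^2}^2\le\gamma .
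\]
Put $u=D^{-1}v$. Then $\|u\|_{L^2}\le C$ and $\|u-\nabla\phi\|_{L^2}^2\le C\gamma$.

\emph{The corrected function.} With $g_i$ and $w_i$ from Proposition~\ref{prop:fd}, define
\[
F=X(\phi)-n^{-1-d/2}\sum_{x,i}u_i(x/n)\big(T_xg_i-\nu[T_xg_i]\big).
\]
The bound on $\nabla_bF$ is immediate, and $R=F-Y_k$ is $C\gamma$-small by Lemma~\ref{lem:static}(a). Since $u$ has compact support, $L_V$ agrees with $L$ on the functions $T_xg_i$ that occur. Therefore
\begin{align}
n^2L_VF={}&-n^{1-d/2}\sum_{x,i}v_i(x/n)(\eta_{x+e_i}-\eta_x)\label{eq:t1}\\
&+n^{1-d/2}\sum_{\{x,x+e_i\}\subset V}\big(n(\phi_{x+e_i}-\phi_x)-u_i(x/n)\big)T_xj_i\label{eq:t2}\\
&+n^{1-d/2}\sum_{x,i}u_i(x/n)\,T_xw_i .\label{eq:t3}
\end{align}

\emph{The drift.} Summation by parts turns the right side of \eqref{eq:t1} into $n^{-d/2}\sum_xh_x\eta_x$, where
\[
h_x=n\sum_i\big(v_i(x/n)-v_i((x-e_i)/n)\big).
\]
We have $\sum_xh_x=0$. By \eqref{eq:bulk}, $\nu[\eta_x]$ is constant on the support of $h$, up to an exponentially small error. So this term equals
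\[
-\kappa_kY_k+n^{-d/2}\sum_x\big(h_x+\kappa_k(\psi_k)_x\big)\big(\eta_x-\nu[\eta_x]\big)+o(1).
\]
The sum is $C\gamma$-small, by Lemma~\ref{lem:static}(a) and the choice of $v$.

\emph{The remaining terms.} The term \eqref{eq:t2} equals $n^2\Div J^0$, where
\[
J^0_{\{x,x+e_i\}}=n^{-1-d/2}\big(n(\phi_{x+e_i}-\phi_x)-u_i(x/n)\big)(\eta_x-\eta_{x+e_i}).
\]
For large $n$, we have $n^2|J^0|^2\le C\gamma$ for every configuration.

We treat \eqref{eq:t3} for one index $i$ at a time and drop the index. Let $m_\ell$ be the number of terms in $S_\ell$. Put
\[
\Phi=L_{Q_\ell}^{-1}W_\ell,\qquad\Xi=\sum_{b\subset Q_\ell}c_b(\nabla_b\Phi)^2 .
\]
Both are local functions. Using Proposition~\ref{prop:fd}, fix $\ell$ so large that
\[
\nu_{\lambda(\rho)}[\Xi]\le3\gamma|Q_\ell|,\qquad m_\ell\ge|Q_\ell|/2,\qquad\|u\|_\infty C_we^{-c\sqrt\ell}\le\sqrt\gamma,
\]
where $C_w$ and $c$ come from Lemma~\ref{lem:flux}. Let $\bar u_x$ be the average of $u((x-y)/n)$ over $|y|\le\ell-\sqrt\ell$. Then
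\begin{align*}
\sum_xu(x/n)T_xw={}&\frac1{m_\ell}\sum_xu(x/n)\,T_x(L_{Q_\ell}\Phi)+\frac1{m_\ell}\sum_xu(x/n)\,T_x(\Pi_{Q_\ell}S_\ell w)\\
&+\sum_x\big(u(x/n)-\bar u_x\big)T_xw .
\end{align*}
Apply Lemma~\ref{lem:flux} to the last two sums. All the bonds involved lie in $V$, because $u$ has compact support. After multiplication by $n^{1-d/2}$, the three sums become $n^2\Div J^1$, $n^2\Div J^2$ and $n^2\Div J^3$, up to an error that is uniformly $o(1)$. We put this error into $R'$.

Our choice of $\ell$ gives $|J^2_b|\le\sqrt\gamma\,n^{-1-d/2}$. Since $u(x/n)-\bar u_x=O(1/n)$, we have $|J_b^3|=O(n^{-2-d/2})$. Hence $n^2|J^2|^2+n^2|J^3|^2\le C\gamma$ for large $n$. Finally,
\[
J_b^1=\frac{n^{-1-d/2}}{m_\ell}\sum_{x:\ b\subset x+Q_\ell}u(x/n)\,\nabla_bT_x\Phi .
\]
This is $O(n^{-1-d/2})$, and the Cauchy--Schwarz inequality gives
\[
n^2|J^1|^2\le\frac4{n^d|Q_\ell|}\sum_xu(x/n)^2\,T_x\Xi .
\]
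By \eqref{eq:bulk} and the convergence $\lambda_n\to\lambda(\rho)$, the $\nu$-mean of the right side is at most $12\gamma\|u\|_{L^2}^2+o(1)$. By Lemma~\ref{lem:static}(a), the right side exceeds its mean by $\gamma$ with probability at most $e^{-cn^d}$. Taking $J$ to be the sum of all these fluxes proves \eqref{eq:gen} and \eqref{eq:genbounds}. \qed

\subsection{Proof of Lemma~\ref{lem:init} (Initial Law)}\label{app:init}

Fix $\phi\in C^\infty([0,1]^d)$ with mean zero and $\|\phi-\psi_1\|_{L^2}\le1/4$. Tile $V$ by cubes $Q$ of side $s=\lfloor\sqrt n\rfloor$, leaving $O(n^{d-1/2})$ sites uncovered. Let $\phi_Q$ be the average of $\phi$ over the cells of $Q$. Consider the event
\[
E=\Big\{N_Q=\Big\lfloor|Q|\Big(\frac N{n^d}+\frac{\phi_Q}{\log n}\Big)\Big\rfloor\text{ for every }Q\Big\}.
\]
By \eqref{eq:bulk}, the $\nu$-mean of $N_Q$ given the configuration outside $Q$ is $|Q|N/n^d+O(s^{d-1})$. Applying Lemma~\ref{lem:static}(c) to one cube after another gives
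\[
-\log\nu(E)\le C\bar a^2+O\big(n^{d-1}+n^{d/2}\log n\big)\le C\bar a^2 .
\]

On $E$ we have $N_V=N+O(n^{d-1/2})$. Map each configuration of $E$ to one with exactly $N$ particles by changing $O(n^{d-1/2})$ sites. Both the multiplicity of this map and the factor by which it changes $\nu$ are at most $\exp(Cn^{d-1/2}\log n)=e^{o(\bar a^2)}$. Its image $E'$ therefore satisfies $\mu(E')\ge\nu(E')\ge e^{-C_0\bar a^2}$.

It remains to evaluate $Y_k$ on $E'$. By the Cauchy--Schwarz inequality, the uncovered and the changed sites contribute $O(n^{d/2-1/4})$. By the Poincar\'e inequality, replacing $\psi_k$ by its average on each tile changes $Y_k$ by $O(n^{d/2-1/2})$. The prescribed values of $N_Q$ then give
\[
Y_k=\bar a\,\big(\langle\phi,\psi_k\rangle+o(1)\big)\qquad\text{uniformly on }E' .
\]
So $Y/\bar a$ lies within $1/4+o(1)$ of the first unit vector. For large $n$, the set $E'$ is thus contained in the event of the lemma. \qed

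\begin{thebibliography}{99}\small

\bibitem{ABF} M. Aizenman, D. J. Barsky and R. Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47 (1987).

\bibitem{Bar} A. D. Barbour. Stein's method for diffusion approximations. \emph{Probab. Theory Related Fields} 84 (1990).

\bibitem{BD} A. Braverman and J. G. Dai. Stein's method for steady-state diffusion approximations of $M/Ph/n+M$ systems. \emph{Ann. Appl. Probab.} 27 (2017). arXiv:1503.00774.

\bibitem{CMR} N. Cancrini, F. Martinelli and C. Roberto. The logarithmic Sobolev constant of Kawasaki dynamics under a mixing condition revisited. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 38 (2002).

\bibitem{Cesi} F. Cesi. Quasi-factorization of the entropy and logarithmic Sobolev inequalities for Gibbs random fields. \emph{Probab. Theory Related Fields} 120 (2001).

\bibitem{Chen} J. P. Chen. The cutoff profile for exclusion processes in any dimension. Preprint (2021).

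\bibitem{DSC} P. Diaconis and L. Saloff-Coste. Logarithmic Sobolev inequalities for finite Markov chains. \emph{Ann. Appl. Probab.} 6 (1996).

\bibitem{DSS} J. Ding, J. Song and R. Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186 (2023).

\bibitem{DS} R. L. Dobrushin and S. B. Shlosman. Completely analytical interactions: constructive description. \emph{J. Stat. Phys.} 46 (1987).

\bibitem{DT} R. L. Dobrushin and B. Tirozzi. The central limit theorem and the problem of equivalence of ensembles. \emph{Comm. Math. Phys.} 54 (1977).

\bibitem{FGW} T. Funaki, C. Gu and H. Wang. Quantitative homogenization and hydrodynamic limit of non-gradient exclusion process. arXiv:2404.12234.

\bibitem{GQ} F. Gao and J. Quastel. Moderate deviations from the hydrodynamic limit of the symmetric exclusion process. \emph{Sci. China Ser. A} 46 (2003).

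\bibitem{GJMM} P. Gon\c{c}alves, M. Jara, R. Marinho and O. Menezes. Sharp convergence to equilibrium for the SSEP with reservoirs. Preprint (2021).

\bibitem{Gross} L. Gross. Logarithmic Sobolev inequalities. \emph{Amer. J. Math.} 97 (1975).

\bibitem{GOVW} N. Grunewald, F. Otto, C. Villani and M. G. Westdickenberg. A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 45 (2009).

\bibitem{Gur} I. Gurvich. Diffusion models and steady-state approximations for exponentially ergodic Markovian queues. \emph{Ann. Appl. Probab.} 24 (2014).

\bibitem{JM} M. Jara and O. Menezes. Non-equilibrium fluctuations of interacting particle systems. arXiv:1810.09526.

\bibitem{KL} C. Kipnis and C. Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer (1999).

\bibitem{Lac1} H. Lacoin. Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion. \emph{Ann. Probab.} 44 (2016).

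\bibitem{Lac2} H. Lacoin. The cutoff profile for the simple exclusion process on the circle. \emph{Ann. Probab.} 44 (2016).

\bibitem{LaSe} C. Landim and S. Sethuraman. Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$. arXiv:2609.37897.

\bibitem{LY} S. L. Lu and H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. \emph{Comm. Math. Phys.} 156 (1993).

\bibitem{LS13} E. Lubetzky and A. Sly. Cutoff for the Ising model on the lattice. \emph{Invent. Math.} 191 (2013).

\bibitem{LS16} E. Lubetzky and A. Sly. Information percolation and cutoff for the stochastic Ising model. \emph{J. Amer. Math. Soc.} 29 (2016).

\bibitem{Pit} J. Pitman. Probabilistic bounds on the coefficients of polynomials with only real zeros. \emph{J. Combin. Theory Ser. A} 77 (1997).

\bibitem{Sal} J. Salez. Universality of cutoff for exclusion with reservoirs. \emph{Ann. Probab.} 51 (2023).

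\bibitem{SY} H. Spohn and H.-T. Yau. Bulk diffusivity of lattice gases close to criticality. \emph{J. Stat. Phys.} 79 (1995).

\bibitem{VY} S. R. S. Varadhan and H.-T. Yau. Diffusive limit of lattice gas with mixing conditions. \emph{Asian J. Math.} 1 (1997).

\bibitem{Wil} D. B. Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14 (2004).

\bibitem{Yau} H.-T. Yau. Logarithmic Sobolev inequality for lattice gases with mixing conditions. \emph{Comm. Math. Phys.} 181 (1996).

\end{thebibliography}
\end{document}
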